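\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\mN}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M_F}
\newcommand{\one}{\mathbf 1}
\newcommand{\vno}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\bd}{\mathsf b}
\newcommand{\uh}{\underline h}

\title{Convergence of the critical contact process and oriented percolation\\
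to superprocesses on path space\\ above the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical contact process and critical oriented percolation on $\Zd$, started from one site. For the spread-out models with $d>4$, we prove that the rescaled measure-valued process, conditioned on survival, converges weakly in Skorokhod space to super-Brownian motion under its canonical measure. Convergence of the $r$-point functions and of the finite-dimensional distributions was known, but tightness had remained open. For long-range oriented percolation with index $\alpha<2$ and $d>2\alpha$, we prove the same result with an $\alpha$-stable spatial motion, together with the asymptotics of the $r$-point functions conjectured by van der Hofstad and Sakai.

Both results follow from a theorem whose only hypotheses are the scaling of the 2-point function and a bound on its decay. The proof needs no small parameter and no lace expansion for the higher-point functions. It is based on martingale inequalities and on a Liouville theorem for set functions that are almost additive.
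\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Introduction}
In the contact process, each infected site of $\Zd$ recovers at rate 1 and transmits the infection at total rate $\lambda$. Oriented percolation is the discrete-time counterpart. When $\lambda$ is critical and $d>4$, a long-lived infection started from one site is expected to look like super-Brownian motion (SBM).

For sufficiently spread-out models, the $r$-point functions were shown to converge to the moment measures of SBM by van der Hofstad and Slade \cite{HSl03} for oriented percolation, and by van der Hofstad and Sakai \cite{HS04,HS10} for the contact process. Combined with the survival asymptotics of van der Hofstad and Holmes \cite{HH13} and a theorem of Holmes and Perkins \cite{HP07}, this gives convergence of the finite-dimensional distributions. Convergence of the range is also known \cite{HP20}. Convergence on path space requires tightness in addition. Van der Hofstad, Holmes and Perkins \cite{HHP17} gave a tightness criterion in terms of the $r$-point functions with $r\le5$ and verified it for lattice trees. For the two models considered here tightness was left open (see also \cite[Section~1]{HP20}), and to our knowledge it has not been proved since.

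This paper strengthens the main theorem of \cite{HS10} above the upper critical dimension in three ways.
\begin{enumerate}
\item We prove weak convergence on path space, for the spread-out contact process and for spread-out oriented percolation in all dimensions $d>4$.
\item We allow the spatial motion to be stable. For the long-range oriented percolation of Chen and Sakai \cite{CS08,CS09}, we prove the conjecture on the $r$-point functions made in \cite[Section~1.4]{HS10}. We also obtain the survival asymptotics and convergence on path space.
\item Our hypotheses concern the 2-point function alone, and are not perturbative. In particular, we obtain the $r$-point functions and the finite-dimensional distributions of nearest-neighbour oriented percolation in high dimensions.
\end{enumerate}
Unlike \cite{HS10}, we obtain no rate of convergence, and we do not treat the local mean-field limit in $d\le4$. In the applications, the hypotheses on the 2-point function are supplied by existing lace-expansion results.

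Several ingredients have precedents. Harmonic functions of the set of infected sites, and the covariance formula of Lemma~\ref{l:mart}, were used for the contact process by Swart \cite{Sw09}. The function $h$ of Proposition~\ref{p:h} is closely related to the incipient infinite cluster of \cite{HHS02}. Durrett and Perkins \cite{DP99} obtained SBM from martingales for contact processes whose range tends to infinity. Proposition~\ref{p:repl} is modelled on the replacement lemmas of hydrodynamics \cite{KL99}. Deducing the survival probability from the limit of the total mass, by a recursion over scales, is the idea of \cite{HH13}, which builds on \cite{KN09}. For unoriented percolation, superprocess limits were recently obtained by Hutchcroft \cite{Hut25}, by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS26}, and by Blanc-Renaudie and Hutchcroft \cite{BRH26}. These works also avoid a lace expansion for the higher-point functions. The last one starts from 2-point asymptotics and a mixing estimate, and Proposition~\ref{p:h}(ii) plays the role of that estimate here.

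\subsection{The models}
Let $D$ be a probability distribution on $\Zd$ with $D(x)=D(-x)$, and let $\lambda>0$. For the \emph{contact process}, we assume $D(o)=0$ and use the graphical representation: recovery marks appear at each site at rate 1, and arrows from $x$ to $y$ appear at rate $\lambda D(y-x)$. For \emph{oriented percolation}, the bonds $((x,n),(y,n+1))$ are independently occupied with probability $\lambda D(y-x)$, which we assume to be less than 1.

For a finite set $B\subset\Zd$, let $\xi^B_u$ be the set of sites $x$ such that $B\times\{0\}$ is connected to $(x,u)$. Put $\xi_u=\xi_u^{\{o\}}$ and
\[
\tau_u(x)=\mP(x\in\xi_u),\qquad
\tau^{(r)}_{\vec u}(\vec x)=\mP(x_i\in\xi_{u_i},\ i=1,\dots,r-1),\qquad
\theta(u)=\mP(\xi_u\ne\vno).
\]
A hat denotes the Fourier transform in the spatial variables, $\hat f(k)=\sum_xe^{ik\cdot x}f(x)$.

We treat both models at once. The letters $u,v,w$ denote unscaled times. For oriented percolation they are integers, $\int_w^u\cdots\,dv$ means $\sum_{v=w}^{u-1}$, $[t]$ is the integer part of $t$, and $\iota=1$. For the contact process, $[t]=t$ and $\iota=0$.

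\subsection{Previous results for the 2-point function}
We consider the following conditions.
\begin{enumerate}[({A}1)]
\item There are $A\in(0,\infty)$, $\alpha\in(0,2]$ and a positive function $a_u$, regularly varying at infinity with index $1/\alpha$, such that $\lim_{u\to\infty}\hat\tau_u(k/a_u)=Ae^{-|k|^\alpha}$ for every $k\in\Rd$.
\item $\int_0^\infty u\,\|\tau_u\|_2^2\,du<\infty$.
\item There are $\eta>0$ and $C<\infty$ such that $\|\tau_u\|_\infty\le C(1+u)^{-2-\eta}$ for all $u$.
\end{enumerate}
Given (A1), condition (A3) implies (A2). For oriented percolation, so does the triangle condition. The next theorem collects known results. The precise inputs, and the short deductions that are needed, are in Section~\ref{s:verify}.

\begin{theorem}[\textbf{Known asymptotics of the 2-point function}]\label{t:2pt}
Let $\lambda=\lambda_{\rm c}$. Conditions {\rm(A1)} and {\rm(A3)} hold for
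\begin{enumerate}[\rm(a)]
\item the spread-out contact process of \cite{HS04,HS10}, with $d>4$, range $L\gg1$ and $\alpha=2$;
\item the spread-out oriented percolation of \cite{HSl03}, with $d>4$, $L\gg1$ and $\alpha=2$;
\item the long-range oriented percolation of \cite{CS09}, where $D(x)\asymp|x|^{-d-\beta}$ for some $\beta>0$, with $\alpha=\beta\wedge2$, $d>2\alpha$ and $L\gg1$.
\end{enumerate}
Conditions {\rm(A1)} and {\rm(A2)} hold for
\begin{enumerate}[\rm(a)]\setcounter{enumi}{3}
\item nearest-neighbour oriented percolation, with $d$ sufficiently large and $\alpha=2$.
\end{enumerate}
\end{theorem}

\subsection{Main results}
We first recall the limit; see \cite{LG99,Per02}. Let $\cC$ be the space of bounded uniformly continuous functions on $\Rd$, and $\cC_+$ its nonnegative cone. Let $S_t$ be the semigroup of the stable process with characteristic function $e^{-t|k|^\alpha}$. Given $\gamma>0$, the equation
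\begin{equation}\label{e:U}
U_t\phi=S_t\phi-\frac\gamma2\int_0^tS_{t'}\big[(U_{t-t'}\phi)^2\big]\,dt'
\end{equation}
defines a nonlinear semigroup on $\cC_+$, continuous in $t$ for the supremum norm. It satisfies $0\le U_t\phi\le S_t\phi$, and $U_t\kappa=\kappa/(1+\gamma\kappa t/2)$ for constants $\kappa$.

Let $\cM$ be the space of finite measures on $\Rd$ with the weak topology. The canonical measure $\mN$ of the superprocess with branching rate $\gamma$ is a $\sigma$-finite measure on continuous $\cM$-valued paths with $X_0=0$. For $0<t_1<\dots<t_n$ and $\phi_i\in\cC_+$,
\begin{equation}\label{e:N}
\mN\big[1-e^{-\sum_iX_{t_i}(\phi_i)}\big]=U_{t_1}\Big(\phi_1+U_{t_2-t_1}\big(\phi_2+\dots+U_{t_n-t_{n-1}}\phi_n\big)\Big)(o),
\qquad \mN(X_t\ne0)=\frac2{\gamma t}.
\end{equation}
For $\alpha=2$ this is SBM. The moments are given by
\begin{equation}\label{e:moments}
\mN\Big[\prod_{i=1}^lX_{t_i}(e^{ik_i\cdot})\Big]=\gamma^{l-1}\hat M^{(l)}_{\vec t}(\vec k),
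\end{equation}
where $\hat M^{(1)}_t(k)=e^{-t|k|^\alpha}$ and, with $I^c=\{1,\dots,l\}\setminus I$,
\[
\hat M^{(l)}_{\vec t}(\vec k)=\int_0^{\min_it_i}\hat M^{(1)}_t(k_1+\dots+k_l)\sum_{\vno\ne I\subset\{2,\dots,l\}}\hat M^{(|I|)}_{\vec t_I-t}(\vec k_I)\,\hat M^{(l-|I|)}_{\vec t_{I^c}-t}(\vec k_{I^c})\,dt .
\]
The rescaled process is
\[
X^T_t=\frac1T\sum_{x\in\xi_{[Tt]}}\delta_{x/a_T}\qquad(T\ge1,\ t\ge0).
\]

\begin{theorem}[\textbf{Convergence to the superprocess}]\label{t:main}
Consider the contact process or oriented percolation, and assume {\rm(A1)--(A2)}. There is $\gamma\in(0,\infty)$ such that the following hold.
\begin{enumerate}[\rm(i)]
\item For all $r\ge2$, $\vec t\in(0,\infty)^{r-1}$ and $\vec k\in\mathbb R^{d(r-1)}$,
\[
\lim_{T\to\infty}T^{-(r-2)}\,\hat\tau^{(r)}_{[T\vec t\,]}(\vec k/a_T)=A\gamma^{r-2}\hat M^{(r-1)}_{\vec t}(\vec k).
\]
\item $\lim_{u\to\infty}u\,\theta(u)=2A/\gamma$. Moreover, for every $s>0$,
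\begin{equation}\label{e:main}
\mP\big(X^T\in\cdot\mid X^T_s\ne0\big)\longrightarrow\mN\big(\,\cdot\mid X_s\ne0\big)\qquad(T\to\infty)
\end{equation}
in the sense of finite-dimensional distributions.
\item If {\rm(A3)} also holds, then \eqref{e:main} holds weakly in the Skorokhod space $D([0,\infty),\cM)$.
\end{enumerate}
\end{theorem}

\begin{cor}[\textbf{Applications}]
In cases {\rm(a)--(c)} of Theorem~\ref{t:2pt}, all of {\rm(i)--(iii)} hold. In case {\rm(d)}, {\rm(i)} and {\rm(ii)} hold.
\end{cor}

Part (iii) is new in each of (a)--(c). Part (i) in case (c) with $\beta<2$ is the conjecture of \cite{HS10}. In cases (a) and (b), parts (i) and (ii) were known, and comparison with \cite{HS10,HSl03} shows that $\gamma=A^2V$, where $V$ is the vertex factor. A formula for $\gamma$ that does not involve expansion coefficients is given in \eqref{e:gamma}.

\subsection{Organization}
In Section~\ref{s:outline}, we reduce Theorem~\ref{t:main} to Propositions~\ref{p:mom}--\ref{p:unif}. Section~\ref{s:mart} contains the martingale bounds and the proof of Proposition~\ref{p:mom}. In Section~\ref{s:aa}, we study almost additive functions and prove the Liouville theorem. Propositions~\ref{p:meanvar} and \ref{p:unif} are proved in Sections~\ref{s:repl} and \ref{s:unif}, and Theorem~\ref{t:2pt} in Section~\ref{s:verify}.

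\section{Outline of the proof}\label{s:outline}
Conditions (A1)--(A2) are assumed from here to the end of Section~\ref{s:unif}, and (A3) only where stated. We fix notation in Section~\ref{ss:not} and state the three main estimates in Section~\ref{ss:est}. The rest of this section proves Theorem~\ref{t:main} assuming them.

\subsection{Notation and elementary facts}\label{ss:not}
The letters $B,B',\Lambda$ denote finite subsets of $\Zd$. We write $B(\psi)=\sum_{x\in B}\psi(x)$, and for $\phi\in\cC$,
\[
L_\phi(B)=\sum_{x\in B}\phi(x/a_T),\qquad\text{so that}\qquad X^T_t(\phi)=T^{-1}L_\phi(\xi_{[Tt]}).
\]
For a function $F$ of finite sets, $P_uF(B)=\mE F(\xi^B_u)$. Let $\cF_u$ be the $\sigma$-field generated by the model up to time $u$. Constants $C,c$ may depend on the model and may change from line to line.

We use additivity, self-duality and the union bound:
\[
\xi^{B\cup B'}_u=\xi^B_u\cup\xi^{B'}_u,\qquad
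\mP(\xi^B_u\cap B'\ne\vno)=\mP(\xi^{B'}_u\cap B\ne\vno),\qquad
\tau_{u+v}\le\tau_u*\tau_v .
\]
All moments of $|\xi_u^B|$ are locally bounded in $u$, by comparison with a branching process. Hence (A1) with $k=0$ gives
\[
K:=\sup_u\|\tau_u\|_1<\infty,\qquad \mE|\xi_u^B|\le K|B|.
\]
From any set of at most $n$ sites, the process dies within unit time with probability at least some $c_n>0$. Thus $|\xi_u|\to\infty$ along the integers on the event of survival, and Fatou's lemma gives $\theta(u)\to0$.

Suppose that $w_T\to\infty$ and $w_T/T\to t\in[0,\infty)$. Then $a_{w_T}/a_T\to t^{1/\alpha}$ by regular variation. By (A1) and L\'evy's theorem, $\sum_y\tau_{w_T}(y)\delta_{y/a_T}$ converges weakly to $A$ times the stable law at time $t$. The translates of $\phi\in\cC$ are equicontinuous, so
\begin{equation}\label{e:mean}
\sup_{x\in\Rd}\Big|\sum_y\tau_{w_T}(y)\,\phi(x+y/a_T)-AS_t\phi(x)\Big|\longrightarrow0 .
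\end{equation}

\subsection{The main estimates}\label{ss:est}

\begin{prop}[\textbf{Moment bounds}]\label{p:mom}
For $q\ge1$,
\begin{equation}\label{e:mom1}
\mE|\xi_u|^q\le C_q(1+u)^{q-1}.
\end{equation}
For $q\ge2$, $\|\psi\|_\infty\le1$ and $w\le u$,
\begin{equation}\label{e:mom2}
\mE\sup_{w\le v\le u}\big|\xi_u(\psi)-\mE[\xi_u(\psi)\mid\cF_v]\big|^q\le C_q(1+u-w)^{q/2}(1+u)^{q/2-1}.
\end{equation}
\end{prop}

\begin{prop}[\textbf{Conditional mean and variance}]\label{p:meanvar}
There is $\gamma\in(0,\infty)$ such that, for all $s,\delta>0$ and $\phi\in\cC$,
\begin{align}
\lim_{T\to\infty}T\,\mE\big|\mE[X^T_{s+\delta}(\phi)\mid\cF_{[Ts]}]-X^T_s(S_\delta\phi)\big|&=0,\label{e:cmean}\\
\lim_{T\to\infty}T\,\mE\big|\Var(X^T_{s+\delta}(\phi)\mid\cF_{[Ts]})-\gamma X^T_s(\chi)\big|&=0,\label{e:cvar}
\end{align}
where $\chi=\int_0^\delta S_{t}[(S_{\delta-t}\phi)^2]\,dt$.
\end{prop}

For the third estimate, fix $t_*\ge1$ and put
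\[
X^*=\sup_{t\le t_*}X^T_t(1),\qquad
\varpi_\phi(\delta)=\sup_{t\le\delta}\|S_t\phi-\phi\|_\infty,\qquad
t^+=\delta(\lfloor t/\delta\rfloor+1).
\]

\begin{prop}[\textbf{Uniform bound on the increments}]\label{p:unif}
Assume {\rm(A3)}. There is $C=C(t_*)$ such that, for all $\eps,\delta\in(0,1)$ and all $\phi\in\cC$ with $\|\phi\|_\infty\le1$,
\[
\limsup_{T\to\infty}T\,\mP\Big(\sup_{t\le t_*}|X^T_t(\phi)-X^T_{t^+}(\phi)|>4\eps+\big(KA\,\varpi_\phi(\delta)+\eps\big)X^*\Big)\le C\delta\eps^{-4}.
\]
\end{prop}

The main difficulty is that the expected progeny of a set $B$ is not proportional to $|B|$, since nearby sites compete. We show that it converges to a limit $h(B)$, and that $h$ is additive up to a pair interaction in $\ell^2(\Zd)$. A law of large numbers then lets us replace any such function of $\xi_u$ by a multiple of $|\xi_u|$. Applied to $h$ and to the variance rate of the martingale $h(\xi_u)$, this gives Proposition~\ref{p:meanvar}. For Proposition~\ref{p:unif}, we condition on the process a time of order $\sqrt T$ earlier. Over that time the fluctuations are negligible, while the distinct families spread out enough for their interaction to be small at all times simultaneously.

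\subsection{The Laplace functional}
We first show that, for $0<t_1<\dots<t_n$ and $\phi_i\in\cC_+$,
\begin{equation}\label{e:Lap}
\lim_{T\to\infty}T\,\mE\big[1-e^{-\sum_iX^T_{t_i}(\phi_i)}\big]=A\,\mN\big[1-e^{-\sum_iX_{t_i}(\phi_i)}\big].
\end{equation}
Fix $\phi\in\cC_+$, $s>0$ and $\delta\le1$. Let $Y=X^T_{s+\delta}(\phi)$, and let $m$ and $\sigma^2$ be its conditional mean and variance given $\cF_{[Ts]}$. Put $\bar m=X^T_s(S_\delta\phi)$ and $\bar\sigma^2=\gamma X^T_s(\chi)$. Since $Y,m\ge0$, Taylor's theorem gives
\[
\big|\mE[e^{-Y}\mid\cF_{[Ts]}]-e^{-m}(1+\tfrac12\sigma^2)\big|\le\tfrac16\,\mE[|Y-m|^3\mid\cF_{[Ts]}],
\]
and $\limsup_TT\,\mE|Y-m|^3\le C\delta^{3/2}$ by \eqref{e:mom2}. Next,
\[
\big|e^{-m}(1+\tfrac12\sigma^2)-e^{-\bar m}(1+\tfrac12\bar\sigma^2)\big|\le|\sigma^2-\bar\sigma^2|+\big(1\wedge|m-\bar m|\big)\big(1+CX^T_s(1)\big).
\]
The expectation of the right side is $o(1/T)$. This follows from Proposition~\ref{p:meanvar}, the Cauchy--Schwarz inequality, and the bound $T\,\mE[X^T_s(1)^2]\le C(s+1/T)$ from \eqref{e:mom1}. Finally, \eqref{e:U} gives $\|U_\delta\phi-S_\delta\phi+\frac\gamma2\chi\|_\infty\le C\delta^2$, so
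\[
\big|e^{-\bar m}(1+\tfrac12\bar\sigma^2)-e^{-X^T_s(U_\delta\phi)}\big|\le C\delta^2\big(X^T_s(1)+X^T_s(1)^2\big).
\]
Combining these bounds,
\begin{equation}\label{e:block}
\limsup_{T\to\infty}T\,\mE\Big|\mE\big[e^{-X^T_{s+\delta}(\phi)}\mid\cF_{[Ts]}\big]-e^{-X^T_s(U_\delta\phi)}\Big|\le C\delta^{3/2},
\end{equation}
where $C$ depends only on upper bounds for $s$ and $\|\phi\|_\infty$.

Now let $0<s<t$. Divide $[s,t]$ into $j$ equal intervals, and apply \eqref{e:block} on each, with test function $U_{t-t'}\phi$ on the interval that ends at $t'$. The errors add up to $O(j^{-1/2})$. Letting $j\to\infty$, we obtain
\begin{equation}\label{e:Markov}
\lim_{T\to\infty}T\,\mE\Big|\mE\big[e^{-X^T_t(\phi)}\mid\cF_{[Ts]}\big]-e^{-X^T_s(U_{t-s}\phi)}\Big|=0 .
\end{equation}
By \eqref{e:Markov}, \eqref{e:mean} and the inequality $|1-e^{-y}-y|\le y^2$,
\[
\limsup_{T\to\infty}\big|T\,\mE[1-e^{-X^T_t(\phi)}]-AS_sU_{t-s}\phi(o)\big|\le Cs .
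\]
Letting $s\downarrow0$ proves \eqref{e:Lap} for $n=1$. For $n>1$, we condition on $\cF_{[Tt_{n-1}]}$ and use \eqref{e:Markov}, \eqref{e:N} and induction.

\subsection{The survival probability and the $r$-point functions}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)--(ii) assuming Propositions~\ref{p:mom}--\ref{p:meanvar}]
Let $\theta_*=2A/\gamma$. Since $\theta(T)\ge\mE[1-e^{-\kappa X^T_1(1)}]$, \eqref{e:Lap} with $\kappa\to\infty$ gives $\liminf_uu\theta(u)\ge\theta_*$. For the converse, note that $1\wedge y\le(1-e^{-\kappa y})/(1-e^{-\kappa})$ for $y\ge0$. By \eqref{e:Lap} with $\kappa\to\infty$,
\begin{equation}\label{e:trunc}
\limsup_{T\to\infty}T\,\mE\big[1\wedge NX^T_1(1)\big]\le\theta_*\qquad\text{for every }N<\infty .
\end{equation}
For integer $T$, the Markov property and a union bound give
\begin{equation}\label{e:surv}
\theta(u+T)\le\mE\big[1\wedge T\theta(u)X^T_1(1)\big].
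\end{equation}
Take $T=T(u)=\lceil4\theta_*/\theta(u)\rceil$. Then $T(u)\to\infty$ and $T\theta(u)\le4\theta_*+1$. Hence $\theta(u+T(u))\le2\theta_*/T(u)\le\theta(u)/2$ for all $u\ge u_0$, say. Let $u_{j+1}=u_j+T(u_j)$. Summing a geometric series, we get $u_{j+1}\le u_0+C/\theta(u_j)$. Thus $u\theta(u)\le u_{j+1}\theta(u_j)\le C$ for $u\in[u_j,u_{j+1}]$.

Now apply \eqref{e:surv} with $T=\lfloor(1-\delta)u\rfloor$, and with $u-T$ in place of $u$. Since $T\theta(u-T)\le C/\delta$, \eqref{e:trunc} gives $\limsup_uu\theta(u)\le\theta_*/(1-\delta)$. Therefore $u\theta(u)\to\theta_*$.

Let $\mu_T=(T/A)\mP$ and $Z=\sum_iX^T_{t_i}(\phi_i)$. The nonnegative variable $\one\{X^T_s\ne0\}-(1-e^{-\kappa X^T_s(1)})$ has $\mu_T$-integral converging to $2/(\gamma s)-U_s\kappa$, which tends to 0 as $\kappa\to\infty$. Also,
\[
(1-e^{-\kappa X^T_s(1)})\,e^{-Z}=(1-e^{-Z-\kappa X^T_s(1)})-(1-e^{-Z}),
\]
and \eqref{e:Lap} applies to both terms on the right. Hence $\mu_T[e^{-Z};X^T_s\ne0]$ converges to the corresponding integral under $\mN$. Together with $X^T_0(1)=1/T$, this proves (ii).

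For (i), we have
\[
T^{-(r-2)}\hat\tau^{(r)}_{[T\vec t\,]}(\vec k/a_T)=A\,\mu_T\Big[\prod_{i=1}^{r-1}X^T_{t_i}(e^{ik_i\cdot})\Big].
\]
The product vanishes unless $X^T_s\ne0$, where $s=\min_it_i$. It is bounded in $L^2(\mu_T)$ by \eqref{e:mom1} and H\"older's inequality. Thus (i) follows from (ii) and \eqref{e:moments}.
\end{proof}

\subsection{Tightness}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii) assuming Propositions~\ref{p:mom}--\ref{p:unif}]
By (ii), $\mP(\,\cdot\mid X^T_s\ne0)\le CT\,\mP(\cdot)$, and it suffices to prove tightness along every sequence $T\to\infty$. We use Jakubowski's criterion \cite[Theorem~II.4.1]{Per02}. It requires that, on every bounded time interval, the mass outside a large ball be uniformly small in probability, and that $X^T(\phi)$ be tight with continuous limit points for every $\phi\in\cC$.

Apply Proposition~\ref{p:unif} with $\phi=1$ and $\eps=\frac12$. Off the exceptional event, $X^*\le4+2\max_jX^T_{j\delta}(1)$, where $1\le j\le t_*/\delta+1$. Since $T\,\mP(X^T_{j\delta}(1)>N)\le K/N$ and $\delta$ is arbitrary,
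\begin{equation}\label{e:sup}
\lim_{N\to\infty}\limsup_{T\to\infty}T\,\mP(X^*>N)=0 .
\end{equation}
If $t<t'\le(t+\delta)\wedge t_*$, then $t'^+$ equals $t^+$ or $(t^+)^+$. So $X^T_t(\phi)-X^T_{t'}(\phi)$ is a sum of at most three of the increments in Proposition~\ref{p:unif}, up to signs. Choosing $N$ large in \eqref{e:sup}, then $\eps$ small, and then $\delta$ small, we obtain, for every $\eps'>0$,
\[
\lim_{\delta\downarrow0}\limsup_{T\to\infty}T\,\mP\Big(\sup_{t,t'\le t_*,\ |t-t'|\le\delta}|X^T_t(\phi)-X^T_{t'}(\phi)|>\eps'\Big)=0 .
\]
This gives the second requirement.

For the first, let $\phi_1:\Rd\to[0,1]$ be continuous, equal to 0 on $\{|x|\le1\}$ and to 1 on $\{|x|\ge2\}$. Put $\phi_R=\phi_1(\cdot/R)$. By scaling, $\varpi_{\phi_R}\le\varpi_{\phi_1}$ for $R\ge1$. For fixed $j$ and $\delta$, \eqref{e:mean} gives $\lim_R\lim_TT\,\mE X^T_{j\delta}(\phi_R)=0$. We use Proposition~\ref{p:unif} and \eqref{e:sup} with the same order of choices as above, and then let $R\to\infty$. This gives
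\[
\lim_{R\to\infty}\limsup_{T\to\infty}T\,\mP\Big(\sup_{t\le t_*}X^T_t(\phi_R)>\eps'\Big)=0,
\]
as required.
\end{proof}

\section{Martingale bounds}\label{s:mart}

\subsection{The basic inequalities}
Let $\partial_zF(B)=F(B\cup\{z\})-F(B)$. For a bounded function $f\ge0$ on $\Zd$, we call $F$ \emph{$f$-Lipschitz} if $|\partial_zF(B)|\le f(z)$ for all $z$ and $B$. In that case $P_wF$ is $(\tau_w*f)$-Lipschitz, since $\xi^{B\cup\{z\}}_w\setminus\xi^B_w\subset\xi^{\{z\}}_w$.

For the contact process, put $\rho=\delta_o+\lambda D$ and
\begin{equation}\label{e:GammaCP}
\Gamma F(B)=\sum_{x\in B}\Big(\partial_xF(B\setminus\{x\})^2+\lambda\sum_zD(z-x)\,\partial_zF(B)^2\Big).
\end{equation}
For oriented percolation, put $\rho=\lambda D$ and $\Gamma F(B)=\Var F(\xi^B_1)$. In this case we fix an enumeration of the bonds $\bd=(x,z)$ from time 0 to time 1. Let $\one_\bd$ be the occupation variable of $\bd$ and $p_\bd$ its mean. Let $\xi^{B,\bd}_1$ be $\xi^B_1$ in the configuration in which $\bd$ is made vacant, and let $d_\bd(B)$ be the conditional expectation of $\partial_zF(\xi_1^{B,\bd})$ given the bonds preceding $\bd$. Revealing the bonds in order gives the martingale decomposition
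\begin{equation}\label{e:GammaOP}
F(\xi^B_1)-P_1F(B)=\sum_{\bd=(x,z):\,x\in B}(\one_\bd-p_\bd)\,d_\bd(B),\qquad
\Gamma F(B)=\sum_{\bd=(x,z):\,x\in B}p_\bd(1-p_\bd)\,\mE[d_\bd(B)^2].
\end{equation}

\begin{lemma}[\textbf{Martingale inequalities}]\label{l:mart}
Let $F$ be $f$-Lipschitz and $F'$ be $f'$-Lipschitz. Fix $u$, and put $M_v=P_{u-v}F(\xi^B_v)$, $f_v=\tau_{u-v-\iota}*f$ and $f'_v=\tau_{u-v-\iota}*f'$. Then
\begin{align}
\Var F(\xi^B_u)&=\mE\int_0^u(\Gamma P_{u-v-\iota}F)(\xi^B_v)\,dv,\label{e:var}\\
\big|\Cov\big(F(\xi^B_u),F'(\xi^B_u)\big)\big|&\le\mE\int_0^u\xi^B_v\big(\rho*(f_vf'_v)\big)\,dv,\label{e:cov}
\end{align}
and, for $q\ge2$ and $w\le u$,
\begin{equation}\label{e:BDG}
\mE\sup_{w\le v\le u}|M_v-M_w|^q\le C_q\,\mE\Big(\int_w^u\xi^B_v(\rho*f_v^2)\,dv\Big)^{q/2}+C_q\,\mE\int_w^u\xi^B_v(\rho*f_v^q)\,dv .
\end{equation}
\end{lemma}

\begin{proof}
For the contact process, $M$ is the compensated sum of its jumps. At time $v$, site $z$ changes state at rate at most $(\rho*\one_{\xi^B_v})(z)$, and the resulting jump of $M$ has size at most $f_v(z)$. For oriented percolation, we split $M_{v+1}-M_v$ as in \eqref{e:GammaOP}. A bond $\bd=(x,z)$ with $x\in\xi^B_v$ then contributes $\one_\bd-p_\bd$ times a predictable factor bounded by $f_v(z)$, and $\mE|\one_\bd-p_\bd|^q\le\rho(z-x)$.

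In both cases, \eqref{e:var} and \eqref{e:cov} follow by computing the predictable brackets. The bound \eqref{e:BDG} follows from the Burkholder--Rosenthal inequality \cite{Bur73,MR14}. For a martingale started at 0 and $q\ge2$, this states that $\mE\sup|M|^q\le C_q\big(\mE\langle M\rangle^{q/2}+\mE\sum|\Delta M|^q\big)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mom}]
Take $F(B)=B(\psi)$ and $f=1$, so that $f_v\le K$. By Jensen's inequality, the right side of \eqref{e:BDG} is at most
\[
C_q\Big((u-w)^{q/2}\sup_{v\le u}\mE|\xi_v|^{q/2}+(u-w)\Big).
\]
With $\psi=1$ and $w=0$, this proves \eqref{e:mom1} for $q=2,4,8,\dots$ by induction from $q=1$. H\"older's inequality gives the other values of $q$. The same display then gives \eqref{e:mom2}.
\end{proof}

\subsection{Pair correlations}
For $g\ge0$ on $\Zd$, write $g(B,B')=\sum_{x\in B}\sum_{y\in B'}g(x-y)$. Define
\[
G=\int_0^\infty\tau_v*\tau_v\,dv .
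\]
By (A2),
\[
\|G\|_2^2=\iint\|\tau_v*\tau_w\|_2^2\,dv\,dw\le K^2\iint\|\tau_{v\vee w}\|_2^2\,dv\,dw<\infty .
\]
Since $\|\tau_u\|_2\le K\|\tau_v\|_2$ for $v\le u$, (A2) also gives $\|\tau_u\|_2\to0$. Furthermore,
\begin{equation}\label{e:tauG}
\tau_u*\tau_u\le CG\qquad\text{for all }u .
\end{equation}
This is trivial in discrete time. For the contact process it follows from $\tau_{u+v}\ge e^{-v}\tau_u$.

\begin{lemma}[\textbf{Pair correlations}]\label{l:pair}
For all $B$, $u$ and $x$,
\begin{equation}\label{e:pair1}
\sum_y\mP(y,\,y+x\in\xi^B_u)\le C|B|\,G(x)+\sum_{z,z'\in B}(\tau_u*\tau_u)(x+z-z').
\end{equation}
Consequently, for every nonnegative $g\in\ell^2(\Zd)$,
\begin{equation}\label{e:pair2}
\mE\,g(\xi^B_u,\xi^B_u)\le C\|g\|_2|B|+(\tau_u*g*\tau_u)(B,B),\qquad
\|\tau_u*g*\tau_u\|_\infty\le K\|\tau_u\|_2\|g\|_2 .
\end{equation}
In particular, $\sup_u\mE\,g(\xi_u,\xi_u)\le C\|g\|_2$.
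\end{lemma}

\begin{proof}
The function $B\mapsto\one\{y\in B\}$ is $\delta_y$-Lipschitz. By \eqref{e:cov}, the covariances of the events $\{y\in\xi^B_u\}$ and $\{y+x\in\xi^B_u\}$, summed over $y$, are at most
\[
\|\rho\|_1\int_0^u\mE|\xi^B_v|\;(\tau_{u-v-\iota}*\tau_{u-v-\iota})(x)\,dv\le C|B|\,G(x).
\]
The products of the two probabilities are bounded using $\mP(y\in\xi^B_u)\le\sum_{z\in B}\tau_u(y-z)$. This proves \eqref{e:pair1}. Multiplying by $g(x)$ and summing over $x$ gives the first part of \eqref{e:pair2}. The second part is Young's inequality.
\end{proof}

\subsection{The interaction between distinct families}
The next lemma is the only place where (A3) is used. Let $g_\ell=\tau_\ell*G*\tau_\ell$.

\begin{lemma}[\textbf{High moments of the interaction}]\label{l:far}
Assume {\rm(A3)}. For $q=2,4,8,\dots$ and $\ell\ge1$,
\[
\mE\|g_\ell*\one_{\xi_u}\|_\infty^q\le C_q(1+u)\,\ell^{-\eta(q-2)} .
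\]
\end{lemma}

\begin{proof}
For $f\ge0$, let $\|f\|_*=\|f\|_\infty+\int_0^\infty\|\tau_w*f\|_\infty\,dw$. We claim that
\begin{equation}\label{e:farind}
\mE\|f*\one_{\xi_u}\|_q^q\le C_q(1+u)\|f\|_*^{q-2}\|f\|_2^2 .
\end{equation}
For $q=2$, this follows from $\|f*\one_{\xi_u}\|_2\le\|f\|_2|\xi_u|$ and \eqref{e:mom1}.

Assume \eqref{e:farind} for $q$. Apply \eqref{e:BDG} with exponent $2q$ to $B\mapsto(f*\one_B)(x)$, which is $f(x-\cdot)$-Lipschitz. Write $w=u-v-\iota$, $k_w=\|\tau_w*f\|_\infty$ and $f^w=\rho*\tau_w*f$. Then
\begin{align*}
\mE(f*\one_{\xi_u})(x)^{2q}\le{}&C(\tau_u*f)(x)^{2q}+C\,\mE\int_0^u\big(\rho*(\tau_w*f)^{2q}*\one_{\xi_v}\big)(x)\,dv\\
&+C\,\mE\Big(\int_0^uk_w\,(f^w*\one_{\xi_v})(x)\,dv\Big)^q .
\end{align*}
We sum over $x$. The first two terms contribute at most $C(1+u)\|f\|_\infty^{2q-2}\|f\|_2^2$. By Jensen's inequality, the third contributes at most
\[
C\|f\|_*^{q-1}\int_0^uk_w\,\mE\|f^w*\one_{\xi_v}\|_q^q\,dv .
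\]
Since $\|f^w\|_*\le C\|f\|_*$ and $\|f^w\|_2\le C\|f\|_2$, the induction hypothesis gives \eqref{e:farind} for $2q$.

Finally, $\|g_\ell\|_2\le K^2\|G\|_2$. By (A3),
\[
\|\tau_w*g_\ell\|_\infty\le C\int_0^\infty(1+\ell\vee w\vee v)^{-2-\eta}\,dv,
\]
so $\|g_\ell\|_*\le C\ell^{-\eta}$. The lemma is now \eqref{e:farind} with $f=g_\ell$.
\end{proof}

\section{Almost additive functions}\label{s:aa}

\subsection{Definition and localization}

\begin{defn}[\textbf{Almost additivity}]
A function $F$ of finite sets is \emph{almost additive with kernel $g$} if $g\in\ell^2(\Zd)$ is nonnegative and symmetric, $|F(B)|\le C|B|$ for some $C$ and all $B$, and
\[
|F(B\cup B')-F(B)-F(B')|\le g(B,B')\qquad\text{whenever }B\cap B'=\vno .
\]
A family is \emph{uniformly} almost additive if one pair $(C,g)$ serves for all its members.
\end{defn}

The basic examples are the hitting functions
\[
W_{\Lambda,\psi}(B)=\sum_x\psi(x)\,\one\{B\cap(x+\Lambda)\ne\vno\}.
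\]
Note that $W_{\{o\},\psi}(B)=B(\psi)$.

\begin{lemma}[\textbf{Hitting functions}]\label{l:hit}
For fixed $\Lambda$, the family $\{P_uW_{\Lambda,\psi}:u\ge0,\ \|\psi\|_\infty\le1\}$ is uniformly almost additive. For $\Lambda=\{o\}$, its kernel can be taken to be $CG$, and each member $F$ satisfies
\begin{equation}\label{e:diff}
|\partial_zF(B)|\le K,\qquad|\partial_zF(B\cup B')-\partial_zF(B)|\le CG(\{z\},B')\qquad\text{for all }z,B,B'.
\end{equation}
\end{lemma}

\begin{proof}
Clearly $|P_uW_{\Lambda,\psi}(B)|\le K|\Lambda||B|$. By duality,
\[
P_uW_{\Lambda,\psi}(B)=\sum_x\psi(x)\,\mP(\xi_u^{x+\Lambda}\cap B\ne\vno).
\]
The failure of additivity at $(B,B')$ is therefore at most
\[
\sum_x\mP\big(\xi^{x+\Lambda}_u\text{ meets both $B$ and $B'$}\big)\le\sum_{y\in B,\,y'\in B'}\sum_x\mP(y-x,\,y'-x\in\xi^\Lambda_u).
\]
By \eqref{e:pair1} and \eqref{e:tauG}, the kernel $C\sum_{z,z'\in\Lambda}G(\cdot+z-z')$ serves.

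For $\Lambda=\{o\}$, we have $\partial_zF(B)=\mE\big[(\xi^{\{z\}}_u\setminus\xi^B_u)(\psi)\big]$. This gives the first bound in \eqref{e:diff}, and bounds the second difference by $\sum_{y\in B'}\mE|\xi^{\{z\}}_u\cap\xi^{\{y\}}_u|$. For $y\ne z$, the summand is the failure of additivity of $P_u|\cdot|$ at $(\{z\},\{y\})$, so it is at most $CG(z-y)$. For $y=z$, it is at most $K\le CG(o)$.
\end{proof}

Let $Q_R=\{0,\dots,R-1\}^d$ and $\omega_R(x)=1\wedge(\|x\|_1/R)$. Define
\[
F^R(B)=R^{-d}\sum_xF\big(B\cap(x+Q_R)\big),\qquad
\|F\|_{(R)}=\sup_{x\in\Zd}\ \max_{\vno\ne B\subset Q_R}\frac{|F(x+B)|}{|B|}.
\]
For $g\in\ell^2$, dominated convergence gives $\|g\omega_R\|_2\to0$ as $R\to\infty$.

\begin{lemma}[\textbf{Localization}]\label{l:loc}
If $F$ is almost additive with kernel $g$, then
\begin{align}
\sup_u\mE|F(\xi_u)-F^R(\xi_u)|&\le C\|g\omega_R\|_2,\label{e:loc1}\\
\mE|F(\xi^B_u)|&\le\big(K\|F\|_{(R)}+C\|g\omega_R\|_2\big)|B|+\big(\tau_u*(g\omega_R)*\tau_u\big)(B,B).\label{e:loc2}
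\end{align}
For $B=\{o\}$, the last term is at most $C\|g\omega_R\|_2$.
\end{lemma}

\begin{proof}
Consider one of the $R^d$ periodic tilings of $\Zd$ by translates of $Q_R$. The sum of $F(B\cap Q)$ over the tiles $Q$ differs from $F(B)$ by at most the sum of $g(x-y)$ over $x,y\in B$ lying in different tiles. The fraction of tilings that separate $x$ from $y$ is at most $\omega_R(x-y)$. Averaging over the tilings, $|F(B)-F^R(B)|\le(g\omega_R)(B,B)$. Also $|F^R(B)|\le\|F\|_{(R)}|B|$. Now apply Lemma~\ref{l:pair}.
\end{proof}

\subsection{Isolated sites}
Fix a kernel $g$ and a number $b>0$, and put
\[
\Iso(B)=\#\big\{x\in B:g(\{x\},B\setminus\{x\})\le b/2\big\},\qquad\uh(B)=\inf_u\mE|\xi^B_u| .
\]
By the Markov property, $\limsup_u\mE|\xi^B_u|\le K\uh(B)$. In particular, $\uh(B)\ge A/K$ for $B\ne\vno$.

\begin{lemma}[\textbf{A positive fraction of the sites is isolated}]\label{l:iso}
\begin{enumerate}[\rm(i)]
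\item If $F\ge0$ is almost additive with kernel $g$, and $F(\{x\})\ge b$ for all $x$, then $F\ge\frac b2\Iso$.
\item There is $c=c(g,b)>0$ such that $\liminf_u\mE\Iso(\xi^B_u)\ge c\,\uh(B)$ for every $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Remove from $B$, one at a time, the sites counted by $\Iso(B)$. Each removal lowers $F$ by at least $b/2$, and the final value of $F$ is nonnegative.

(ii) Let $Q(x)=\{y:\|y-x\|_\infty\le R\}$. For each $x$, we define an event $E_x$.
\begin{itemize}
\item For oriented percolation, fix $z_0$ with $D(z_0)>0$. Let $E_x$ be the event that, among the bonds starting in $Q(x)\times\{0\}$, exactly $(x,x+z_0)$ is occupied.
\item For the contact process, let $z_0=o$. Let $E_x$ be the event that, during $[0,1]$, no arrow starts in $Q(x)$, every site of $Q(x)\setminus\{x\}$ has a recovery mark, and $x$ has none.
\end{itemize}
In both cases $\mP(E_x)=c_R>0$ does not depend on $x$. For $x\in B$, on $E_x$,
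\[
\xi^B_1=\{x+z_0\}\cup\xi_1^{B\setminus Q(x)} .
\]
Moreover,
\begin{equation}\label{e:FKG}
\mP\big(y\in\xi_1^{B\setminus Q(x)}\mid E_x\big)\le3\,\mP\big(y\in\xi_1^{B\setminus Q(x)}\big).
\end{equation}
For oriented percolation the two events are independent. For the contact process, $E_x$ is the intersection of a decreasing event and an independent event of probability $e^{-1}$, namely that $x$ has no mark. Dropping the latter and applying the Harris--FKG inequality gives \eqref{e:FKG}.

Let $\tilde g_R(y)=(g*\tau_1)(y+z_0)\one\{\|y\|_\infty>R\}$, so that $\|\tilde g_R\|_2\to0$ as $R\to\infty$. By Markov's inequality and \eqref{e:FKG}, the probability that $E_x$ occurs and $x+z_0$ is counted by $\Iso(\xi^B_1)$ is at least $c_R\big(1-\frac6b\tilde g_R(\{x\},B)\big)$. Summing over $x\in B$, and using the Markov property at time $u$,
\begin{equation}\label{e:iso}
\mE\Iso(\xi^B_{u+1})\ge c_R\Big(\mE|\xi^B_u|-\tfrac6b\,\mE\,\tilde g_R(\xi^B_u,\xi^B_u)\Big).
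\end{equation}
For $w\le u$, the Markov property at time $w$ and \eqref{e:pair2} give
\[
\mE\,\tilde g_R(\xi^B_u,\xi^B_u)\le C\|\tilde g_R\|_2\,\mE|\xi^B_w|+K\|\tau_{u-w}\|_2\|\tilde g_R\|_2\,\mE|\xi^B_w|^2 .
\]
Let $u\to\infty$ and then take the infimum over $w$. The upper limit of the left side is thus at most $C\|\tilde g_R\|_2\,\uh(B)$, with $C$ independent of $B$. Choose $R$ with $\frac6bC\|\tilde g_R\|_2\le\frac12$. Then \eqref{e:iso} gives (ii) with $c=c_R/2$.
\end{proof}

\subsection{The Liouville theorem}
Call $(H_n)_{n\in\mathbb Z}$ a \emph{harmonic family} if it is uniformly almost additive and $P_1H_n=H_{n+1}$ for all $n$. Harmonic families form a vector space.

They arise as follows. Let $u_j\to\infty$, and let $F_j=W_{\Lambda,\psi_j}$ with $\Lambda$ fixed and $\psi_j$ uniformly bounded. There are countably many finite sets, so along a subsequence $P_{u_j+n}F_j(B)$ converges for all $n$ and $B$. The limit is a harmonic family, by Lemma~\ref{l:hit} and dominated convergence. We fix one such limit $(h_n)$ for $F_j=|\cdot|$ and $u_j=j$. It satisfies
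\begin{equation}\label{e:hn}
h_n(\{x\})=A,\qquad\uh\le h_n\le K\uh .
\end{equation}

\begin{prop}[\textbf{Liouville theorem}]\label{p:Liou}
If $(H_n)$ is a harmonic family with $H_n(\{x\})=0$ for all $n$ and $x$, then $H_n=0$ for all $n$.
\end{prop}

\begin{proof}
For every $j\ge0$, we have $|H_n(B)|=|P_jH_{n-j}(B)|\le C\,\mE|\xi^B_j|$. Hence $|H_n|\le Ch_n$, and
\[
\kappa=\sup_{n}\sup_{B\ne\vno}\frac{H_n(B)}{h_n(B)}
\]
is finite. Suppose that $\kappa>0$. Then $F_n=\kappa h_n-H_n$ is a nonnegative harmonic family with $F_n(\{x\})=\kappa A$. Apply Lemma~\ref{l:iso} with the kernel of this family and with $b=\kappa A$. For every $j\ge0$,
\[
F_n(B)=\mE F_{n-j}(\xi^B_j)\ge\tfrac b2\,\mE\Iso(\xi^B_j).
\]
Letting $j\to\infty$ and using \eqref{e:hn}, we find $c>0$ such that $F_n(B)\ge c\,h_n(B)$ for all $n$ and $B$. Thus $H_n\le(\kappa-c)h_n$, which contradicts the definition of $\kappa$. So $H_n\le0$. The same argument applies to $-H_n$.
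\end{proof}

\begin{prop}[\textbf{The harmonic function}]\label{p:h}
\begin{enumerate}[\rm(i)]
\item The limit $h(B)=\lim_{u\to\infty}\mE|\xi^B_u|$ exists. It is translation invariant and almost additive, and it satisfies \eqref{e:diff}. Also $P_uh=h$, $h(\{o\})=A$ and $h(B)\le A|B|$.
\item $\lim_{u\to\infty}P_uW_{\Lambda,1}(B)=h(\Lambda)h(B)/A$.
\item If $\phi\in\cC$, $w_T\to\infty$ and $w_T=O(T)$, then for every $B$,
\[
\lim_{T\to\infty}\ \sup_{x\in\Zd}\big|P_{w_T}L_\phi(x+B)-h(B)\,S_{w_T/T}\phi(x/a_T)\big|=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $u_j$ and $F_j$ be as above. Suppose that $P_{u_j+n}F_j(\{y\})\to bA$ for all $n$ and $y$, where $b$ is a constant. If $(H_n)$ is a subsequential limit of $(P_{u_j+n}F_j)$, then Proposition~\ref{p:Liou} applies to $(H_n-bh_n)$. Therefore
\begin{equation}\label{e:ratio}
P_{u_j}F_j(B)\longrightarrow b\,h_0(B)\qquad\text{for every }B .
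\end{equation}

(i) Take $F_j=|\cdot|$, $b=1$ and an arbitrary sequence $u_j\to\infty$. This shows that $h$ exists and equals $h_0$. The remaining properties pass to the limit, the last one from $\mE|\xi^B_u|\le|B|\,\mE|\xi_u|$.

(ii) By duality, $P_uW_{\Lambda,1}(\{y\})=\mE|\xi^\Lambda_u|\to h(\Lambda)$. So \eqref{e:ratio} applies with $b=h(\Lambda)/A$.

(iii) Let $x_T\in\Zd$ be arbitrary. Passing to a subsequence, we may assume that $w_T/T\to t$ and $S_t\phi(x_T/a_T)\to b$. Take $F_T(B)=L_\phi(x_T+B)$. By \eqref{e:mean}, $P_{w_T+n}F_T(\{y\})\to bA$ for all $n$ and $y$. Now \eqref{e:ratio} gives the claim.
\end{proof}

\section{The conditional mean and variance}\label{s:repl}

\subsection{A law of large numbers}

\begin{prop}[\textbf{Replacement}]\label{p:repl}
Let $\Phi$ be translation invariant and almost additive. Then
\[
\nu(\Phi)=A^{-1}\lim_{u\to\infty}\mE\Phi(\xi_u)
\]
exists. Let $\phi\in\cC$, and let $(F_T)$ be uniformly almost additive with
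\begin{equation}\label{e:replhyp}
\lim_{T\to\infty}\ \sup_{x\in\Zd}\big|F_T(x+B)-\phi(x/a_T)\Phi(B)\big|=0\qquad\text{for every }B .
\end{equation}
Then, whenever $u_T\to\infty$,
\begin{equation}\label{e:repl}
\lim_{T\to\infty}\mE\big|F_T(\xi_{u_T})-\nu(\Phi)L_\phi(\xi_{u_T})\big|=0 .
\end{equation}
\end{prop}

\begin{proof}
We first treat hitting functions. Fix $\Lambda$, write $\phi_T=\phi(\cdot/a_T)$, and put
\[
H_T=W_{\Lambda,\phi_T}-A^{-1}h(\Lambda)L_\phi,\qquad H=W_{\Lambda,1}-A^{-1}h(\Lambda)|\cdot| .
\]
We claim that
\begin{equation}\label{e:replW}
\mE|H_T(\xi_{u_T})|\to0 .
\end{equation}
Fix $\ell\in\{1,2,\dots\}$. The functions $H_T$ are $C$-Lipschitz. By \eqref{e:cov}, the conditional variance of $H_T(\xi_u)$ given $\cF_{u-\ell}$ is at most $C\ell|\xi_{u-\ell}|$. Hence, by the Cauchy--Schwarz inequality,
\[
\mE\big|H_T(\xi_u)-P_\ell H_T(\xi_{u-\ell})\big|\le C\sqrt\ell\;\mE|\xi_{u-\ell}|^{1/2}\le C\sqrt{\ell\,\theta(u-\ell)},
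\]
which tends to 0 as $u\to\infty$.

By Lemma~\ref{l:hit}, the functions $P_\ell H_T$ are almost additive with a kernel $g$ that depends on neither $\ell$ nor $T$. For every $B$, uniform continuity of $\phi$ gives $H_T(x+B)-\phi_T(x)H(B)\to0$ uniformly in $x$. By dominated convergence, the same holds for $P_\ell H_T$ and $P_\ell H$. Therefore \eqref{e:loc2}, applied to $P_\ell H_T$, gives
\[
\limsup_{T\to\infty}\mE|H_T(\xi_{u_T})|\le K\|\phi\|_\infty\|P_\ell H\|_{(R)}+C\|g\omega_R\|_2 .
\]
As $\ell\to\infty$, the first term vanishes by Proposition~\ref{p:h}(i)--(ii) and translation invariance. Then we let $R\to\infty$. This proves \eqref{e:replW}.

Now consider the general case. The functions $B\mapsto\one\{B\cap\Lambda\ne\vno\}$, with $\vno\ne\Lambda\subset Q_R$, span the functions of $B\subset Q_R$ that vanish at $\vno$. So we can write $\Phi(B)=\sum_\Lambda c_\Lambda\one\{B\cap\Lambda\ne\vno\}$ for $B\subset Q_R$. Then $\Phi^R=R^{-d}\sum_\Lambda c_\Lambda W_{\Lambda,1}$, and Proposition~\ref{p:h}(ii) gives
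\[
A^{-1}\mE\Phi^R(\xi_u)\longrightarrow\nu_R:=A^{-1}R^{-d}\sum_\Lambda c_\Lambda h(\Lambda).
\]
By \eqref{e:loc1}, $\nu(\Phi)$ exists and $\nu_R\to\nu(\Phi)$.

At most $R^d|B|$ translates of $Q_R$ meet $B$. Thus \eqref{e:replhyp} implies that, for fixed $R$ and uniformly in $B$,
\[
\Big|F_T^R(B)-R^{-d}\sum_\Lambda c_\Lambda W_{\Lambda,\phi_T}(B)\Big|\le o(1)\,|B| .
\]
With \eqref{e:replW}, this gives $\mE|F^R_T(\xi_{u_T})-\nu_RL_\phi(\xi_{u_T})|\to0$. Applying \eqref{e:loc1} to $F_T$ and letting $R\to\infty$ proves \eqref{e:repl}.
\end{proof}

\subsection{The branching rate}

\begin{lemma}[\textbf{Almost additivity of the variance rate}]\label{l:Gamma}
The functions $\Gamma F$, where $F$ ranges over the functions satisfying \eqref{e:diff}, are uniformly almost additive.
\end{lemma}

\begin{proof}
By \eqref{e:GammaCP}--\eqref{e:GammaOP}, $0\le\Gamma F(B)\le C|B|$. Let $B$ and $B'$ be disjoint, and let $x\in B$. We compare the terms indexed by $x$ in $\Gamma F(B\cup B')$ and in $\Gamma F(B)$.

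For the contact process, \eqref{e:diff} shows that they differ by at most $C(\rho*G)(\{x\},B')$, and $\rho*G\le\rho*G*\rho$. For oriented percolation and $\bd=(x,z)$, we have $\xi_1^{B\cup B',\bd}=\xi_1^{B,\bd}\cup\xi_1^{B'}$. So \eqref{e:diff} gives
\[
\big|\mE[d_\bd(B\cup B')^2]-\mE[d_\bd(B)^2]\big|\le C\,\mE\,G(\{z\},\xi_1^{B'})\le C(G*\rho)(\{z\},B').
\]
We multiply this by $p_\bd(1-p_\bd)\le\rho(z-x)$ and sum over $z$.

The same bounds hold with $B$ and $B'$ interchanged. In both models, $C\rho*G*\rho\in\ell^2$ is therefore a kernel.
\end{proof}

By Proposition~\ref{p:h}(i) and Lemma~\ref{l:Gamma}, $\Gamma h$ is translation invariant and almost additive. We define
\begin{equation}\label{e:gamma}
\gamma=\nu(\Gamma h)=A^{-1}\lim_{u\to\infty}\mE\,\Gamma h(\xi_u).
\end{equation}
By \eqref{e:var}, this says that the martingale $h(\xi_u)$ has variance asymptotic to $A\gamma u$. Since $h(\{o\})=A>0$ and the origin can die without offspring, $\Gamma h(\{o\})>0$. Lemma~\ref{l:iso} with $F=\Gamma h$ now shows that $\gamma>0$.

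\begin{proof}[Proof of Proposition~\ref{p:meanvar}]
Let $u=[Ts]$ and $u'=[T(s+\delta)]$. By Lemma~\ref{l:hit} and Proposition~\ref{p:h}(iii), the functions $F_T=P_{u'-u}L_\phi$ satisfy the hypotheses of Proposition~\ref{p:repl}, with $\Phi=h$ and with $S_\delta\phi$ in place of $\phi$. Since $P_vh=h$, we have $\nu(h)=1$. Thus
\begin{equation}\label{e:cmean2}
\mE\big|\mE[L_\phi(\xi_{u'})\mid\cF_u]-L_{S_\delta\phi}(\xi_u)\big|\to0,
\end{equation}
which is \eqref{e:cmean}.

For \eqref{e:cvar}, write $v=[Tt]$ and $F_{T,t}=P_{u'-v-\iota}L_\phi$. By \eqref{e:var},
\begin{equation}\label{e:cvar2}
T^{-1}\Var\big(L_\phi(\xi_{u'})\mid\cF_u\big)=\int_{u/T}^{u'/T}\mE\big[\Gamma F_{T,t}(\xi_v)\mid\cF_u\big]\,dt,
\end{equation}
where the integral is a Lebesgue integral in both models.

Fix $t\in(s,s+\delta)$ and let $\psi_t=S_{s+\delta-t}\phi$. By Proposition~\ref{p:h}(iii), $F_{T,t}(x+B)-\psi_t(x/a_T)h(B)\to0$ uniformly in $x$, for every $B$. These functions are uniformly Lipschitz. Dominated convergence in the definition of $\Gamma$ therefore gives
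\[
\sup_x\big|\Gamma F_{T,t}(x+B)-\psi_t(x/a_T)^2\,\Gamma h(B)\big|\to0 .
\]
By Lemmas~\ref{l:hit} and \ref{l:Gamma}, Proposition~\ref{p:repl} applies, and yields $\mE|\Gamma F_{T,t}(\xi_v)-\gamma L_{\psi_t^2}(\xi_v)|\to0$.

We now use \eqref{e:cmean2} with $t-s$ and $\psi_t^2$ in place of $\delta$ and $\phi$. It shows that the integrand in \eqref{e:cvar2} differs from $\gamma L_{S_{t-s}[\psi_t^2]}(\xi_u)$ by a term that tends to 0 in $L^1(\mP)$. Both are bounded in $L^1(\mP)$ uniformly in $t$ and $T$. Integrating over $t$ and using dominated convergence proves \eqref{e:cvar}.
\end{proof}

\section{The uniform bound on the increments}\label{s:unif}

\begin{proof}[Proof of Proposition~\ref{p:unif}]
Let $\ell=\lceil\sqrt T\rceil$ and $u^-=(u-2\ell)\vee0$. Let $\mathbb G$ be the set of points of $[0,Tt_*]$ that belong to $\mathbb Z$ for oriented percolation, and to $T^{-1}\mathbb Z$ for the contact process. Thus $|\mathbb G|\le CT^2$. Let $\eps_1>0$, to be chosen below. We consider four events.

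\begin{enumerate}[(E1)]
\item (Contact process only.) For every $u\in\mathbb G$, the number $J_u$ of jumps of $\xi$ during $[u,u+1/T]$ is at most $\eps T$.

Given $|\xi_u|=n$, $J_u$ is dominated by the number of births in time $1/T$ in a Yule process of rate $1+\lambda$ started from $n$ individuals. This is a sum of $n$ independent geometric variables with mean $O(1/T)$. Hence $\mE J_u^4\le C\,\mE(1+|\xi_u|/T)^4\le C$ by \eqref{e:mom1}. So (E1) fails with probability $O(T^2T^{-4})=o(1/T)$.

\item For every $u\in\mathbb G$, $|L_\phi(\xi_u)-P_{u-u^-}L_\phi(\xi_{u^-})|\le\eps T$.

By \eqref{e:mom2} with $q=10$, this fails with probability $O(T^2\ell^5T^4T^{-10})=o(1/T)$.

\item For every $u\in\mathbb G$, $\|g_\ell*\one_{\xi_{u^-}}\|_\infty\le\eps_1$.

By Lemma~\ref{l:far}, this fails with probability $O(T^3\ell^{-\eta(q-2)})$, which is $o(1/T)$ for $q$ large.

\item For every $1\le j\le t_*/\delta+1$, with $u_j=[Tj\delta]$, and for every time $v\ge0$ with $u_j-2\delta T\le v\le u_j$,
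\[
|L_\phi(\xi_{u_j})-P_{u_j-v}L_\phi(\xi_v)|\le\eps T .
\]
By \eqref{e:mom2} with $q=4$, for large $T$ this fails with probability at most
\[
C\delta^{-1}(\delta T)^2\,T\,(\eps T)^{-4}=C\delta\eps^{-4}/T .
\]
\end{enumerate}

Assume that these events occur, and let $t\le t_*$. Let $u$ be the largest point of $\mathbb G$ not exceeding $Tt$, and let $u^+=[Tt^+]$. Then $w=u^+-u$ lies in $[0,\delta T+1]$, and $u^+-u^-\le2\delta T$ for large $T$. By (E1), (E2) and (E4),
\begin{equation}\label{e:three}
T\,|X^T_t(\phi)-X^T_{t^+}(\phi)|\le3\eps T+\big|P_{u-u^-}L_\phi(\xi_{u^-})-P_{u^+-u^-}L_\phi(\xi_{u^-})\big| .
\end{equation}
If $u<2\ell$, then $u^-=0$, and the last term is at most $2K\le\eps T$ for large $T$. Otherwise it equals $|P_\ell F(\xi_{u^-})|$, where
\[
F=P_\ell L_\phi-P_{w+\ell}L_\phi .
\]
By Lemma~\ref{l:hit}, $F$ is almost additive with kernel $CG$.

Proposition~\ref{p:h}(iii) holds for every choice of $w_T$, so it holds uniformly over $\ell\le w_T\le2T$. Together with $h(B)\le A|B|$ and the strong continuity of $S_t$ on $\cC$, it gives
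\[
\|F\|_{(R)}\le A\,\varpi_\phi(\delta)+o(1)
\]
for each fixed $R$, uniformly in $w$. Now \eqref{e:loc2} and $\omega_R\le1$ yield, for every $B$,
\[
|P_\ell F(B)|\le\Big(KA\,\varpi_\phi(\delta)+o(1)+C\|G\omega_R\|_2+C\|g_\ell*\one_B\|_\infty\Big)|B| .
\]
Choose $R$ and $\eps_1$ so that $C\|G\omega_R\|_2+C\eps_1\le\eps/2$, and take $B=\xi_{u^-}$. By (E3) and $|\xi_{u^-}|\le TX^*$, the last term of \eqref{e:three} is at most $(KA\,\varpi_\phi(\delta)+\eps)\,TX^*$ for large $T$, uniformly in $t$. This completes the proof of Proposition~\ref{p:unif}, and hence of Theorem~\ref{t:main}.
\end{proof}

\section{Verification of the conditions on the 2-point function}\label{s:verify}

\begin{proof}[Proof of Theorem~\ref{t:2pt}]
(a)--(b) By \cite{HS04} (restated as \cite[Theorem~1.1(i)]{HS10}) and \cite[Theorem~1.1]{HSl03}, there are $A,c\in(0,\infty)$ such that, at $\lambda_{\rm c}$,
\[
\hat\tau_u(k/\sqrt{cu})\to Ae^{-|k|^2/(2d)},\qquad\|\tau_u\|_\infty\le C(1+u)^{-d/2}.
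\]
These are (A1) with $a_u=\sqrt{cu/(2d)}$, and (A3) with $\eta=(d-4)/2$.

(c) In \cite{CS08,CS09}, $D(x)$ is proportional to $\mathfrak h(x/L)$. Here $\mathfrak h$ is a bounded, piecewise continuous, lattice-symmetric probability density with $\mathfrak h(x)\asymp|x|^{-d-\beta}$ for large $x$. As in \cite{CS09}, we assume that, as $k\to0$, $1-\hat D(k)$ is asymptotic to a positive multiple of $|k|^\alpha$ if $\beta\ne2$, and of $|k|^2\log(1/|k|)$ if $\beta=2$. We use the following results, valid for $d>2\alpha$ and $L\gg1$.
\begin{itemize}
\item At $\lambda_{\rm c}$, $\hat\tau_u(0)\to A\in(0,\infty)$ \cite[Corollary~1.3 and Theorem~1.5(i)]{CS08}.
\item At $\lambda_{\rm c}$, $\hat\tau_u(k/a_u)/\hat\tau_u(0)\to e^{-|k|^\alpha}$, where $a_u=cu^{1/\alpha}$ if $\beta\ne2$ and $a_u=c\sqrt{u\log u}$ if $\beta=2$ \cite[Theorem~1.1]{CS09}.
\item Uniformly in $\lambda<\lambda_{\rm c}$, $k\in[-\pi,\pi]^d$ and $\vartheta\in[-\pi,\pi]$, we have $1-\hat D(k)\ge c|k|^\alpha$ and
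\[
\Big|\sum_{u\ge0}\hat\tau_u(k)e^{iu\vartheta}\Big|\le\frac C{|\vartheta|+1-\hat D(k)}
\]
\cite[Proposition~1.1 and Theorem~1.2]{CS08}.
\end{itemize}
The first two give (A1). By the third and Parseval's identity in $\vartheta$,
\[
\sum_u\hat\tau_u(k)^2\le C|k|^{-\alpha}.
\]
This bound extends to $\lambda_{\rm c}$ by Fatou's lemma, because each $\hat\tau_u(k)$ is left-continuous in $\lambda$.

Fix $q\in(2,d/\alpha)$ and an integer $j\ge q$. For $u\ge2j$, let $n=\lfloor u/(2j)\rfloor$. If $1\le v_1,\dots,v_j\le n$, then repeated use of $\tau_{v+w}\le\tau_v*\tau_w$ gives
\[
\|\tau_u\|_\infty\le K\|\tau_{v_1}*\tau_{v_1}*\dots*\tau_{v_j}*\tau_{v_j}\|_\infty\le K\int_{[-\pi,\pi]^d}\prod_{i=1}^j\hat\tau_{v_i}(k)^2\,\frac{d^dk}{(2\pi)^d}.
\]
Averaging over $v_1,\dots,v_j$, we obtain
\[
\|\tau_u\|_\infty\le C\int_{[-\pi,\pi]^d}\Big(K^2\wedge\frac C{n|k|^\alpha}\Big)^j\,d^dk\le Cn^{-q}\int_{[-\pi,\pi]^d}|k|^{-\alpha q}\,d^dk\le Cu^{-q}.
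\]
This is (A3).

(d) For the critical nearest-neighbour model in high dimensions, Nguyen and Yang proved that $\hat\tau_u(k/\sqrt u)\to Ae^{-c|k|^2}$ with $A,c\in(0,\infty)$ \cite{NY95}, which is (A1). They also proved that the triangle diagram is finite \cite{NY93}. This implies (A2), because
\[
\sum_{v,w\ge0}\sum_x(\tau_v*\tau_w)(x)\,\tau_{v+w}(x)\ge\sum_{u\ge0}(u+1)\|\tau_u\|_2^2 .\qedhere
\]
\end{proof}

\end{document}
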